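# Rigid rational curves are Zariski dense in $\overline M_{0,n}$ for every $n\ge 8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 8$ we construct a Zariski dense set of smooth rational curves with negative normal bundle in $\overline M_{0,n}$. These curves are rigid in the strong sense of Keel and McKernan: no multiple of them moves. The bound on $n$ is optimal. The curves in $\overline M_{0,8}$ are lifts of explicit chains of boundary curves in characteristic $p$.

## 1. Introduction

We work over $\mathbb C$ unless stated otherwise. Following Keel and McKernan ([KM], [CT, Def. 1.1]), a complete curve $C$ on a variety $X$ *moves* if there are a proper flat family of curves $S\to B$ over a curve germ $(B,b_0)$ and a morphism $h:S\to X$ with $\dim h(S)=2$ and $h(S_{b_0})=C$ as sets. Otherwise $C$ is *rigid*. Rigid curves meeting the interior $M_{0,n}$ are the obstacle in Keel and McKernan's approach to Fulton's conjecture [CT, Thm. 2.2].

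### Previous results

Chen [Ch, Thms. 1.1, 1.2, Cor. 1.3] used square-tiled surfaces to produce a Zariski dense set of Teichmüller curves in $\overline M_{0,n}$ for even $n\geq 8$. For odd $n$ his curves lie in the boundary [Ch, Cor. 1.4]. Their rigidity comes from theorems of McMullen [McM] and Möller [Mö], which concern maps of punctured curves to the open moduli space. Castravet and Tevelev [CT, §1] raised the problem of deciding whether Chen's curves are rigid in the sense above.

Castravet and Tevelev also constructed a rigid curve meeting the interior of $\overline M_{0,12}$, and some rigid maps. Moon and Swinarski [MS, §5.1] discuss further candidates. To my knowledge, no rigid curve meeting the interior was known for $5\le n<12$, and no $\overline M_{0,n}$ was known to contain infinitely many. (For rigid divisors, see Braun's recent paper [Br] and its references.)

### New results

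Call a smooth rational curve in a smooth variety *negative* if its normal bundle $N$ is a sum of line bundles of negative degree. Equivalently, $H^0(N)=0$.

**Theorem A.** *For every $n\ge 8$, the negative smooth rational curves in $\overline M_{0,n}$ that meet $M_{0,n}$ have Zariski dense union. All of them are rigid. For $n=8$, those with normal bundle $\mathcal O(-1)^{\oplus 4}$ are already Zariski dense.*

This improves Chen's theorem on $\overline M_{0,n}$ in three ways. It includes odd $n$. The curves are smooth and rational. They are rigid in the compact space, both infinitesimally and with all their multiples.

The last point cannot be achieved with Chen's curves. The following observation settles the problem of Castravet and Tevelev.

**Proposition B.** *Every one of Chen's Teichmüller curves moves in $\overline M_{0,2g+2}$. Even the map from its complete normalization deforms, so the rigidity in [Ch] must be understood for the punctured curves.*

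The range in Theorem A is optimal, for a known reason [CT, §2]. We have
$$-K_{\overline M_{0,n}}=\sum_{k=2}^{\lfloor n/2\rfloor}\Big(2-\frac{k(n-k)}{n-1}\Big)\Delta_k ,$$
where $\Delta_k$ is the sum of the boundary divisors of type $(k,n-k)$. A rational curve $C$ deforms in dimension at least $-K\cdot C+n-6$. If $C$ meets the interior, the formula shows that this is positive for $n=6,7$. It is also positive for $n=5$, because the ten lines of the quintic del Pezzo surface form its boundary. Hence:

**Corollary.** *For $n\ge5$, the space $\overline M_{0,n}$ contains a rigid rational curve meeting $M_{0,n}$ if and only if $n\ge 8$. In that case such curves are Zariski dense.*

### Method

Castravet and Tevelev observed that their rigid curves break modulo suitable primes. We reverse this. We build a long chain $Z$ of rational curves in the boundary of $\overline M_{0,8}$ over $\mathbb F_p$, with $H^0(N_Z)=H^1(N_Z)=0$. It therefore lifts to characteristic zero. Its two halves meet only because of a congruence modulo $p$, and this forces the lift to be irreducible. Lifting reducible curves to obtain irreducible ones is an idea used for K3 surfaces by Bogomolov, Hassett and Tschinkel [BHT] and by Li and Liedtke [LL].

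Sections 2–6 treat $n=8$, Section 7 treats $n>8$, and Section 8 proves Proposition B. The rigidity assertion of Theorem A is the following standard fact.

**Lemma 1.1.** *A negative curve $C$ in a smooth projective variety $X$ is rigid.*

*Proof.* Let $E$ be the exceptional divisor of $\mathrm{Bl}_CX$. Since $N^\vee$ is ample, so is $-E|_E$.

Suppose $C$ moves. We may assume that $B$ is smooth. Replace $S$ by a resolution of a component with two-dimensional image, chosen so that $h$ lifts to $\mathrm{Bl}_CX$. The general fibre is not contracted and has nonnegative intersection with $E$. The special fibre is then not contracted either, and it maps into $E$. So it has negative intersection with $E$, a contradiction. ∎

## 2. Elementary curves in the boundary

Until Section 6, $X=\overline M_{0,8}$ is the smooth projective moduli scheme over $\mathbb Z$. We use the following standard facts [Kn, Ke, Ka].

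The boundary divisor $D_I=D_{I^c}$ is $\overline M_{0,I\cup *}\times\overline M_{0,I^c\cup *}$, with normal bundle $-\psi_*-\psi_*$. Two boundary divisors meet only if their partitions are compatible. In particular, distinct divisors of type $(4,4)$ are disjoint. For distinct triples $I,J$, the divisors $D_I$ and $D_J$ meet only if $I\cap J=\emptyset$.

Let $J$ be a set of three or four labels and $\Lambda$ a local ring. A *configuration* on $J$ is a tuple $(x_j)\in\Lambda^J$ whose residues take at least three values, up to affine transformations. Put $*$ at $\infty$. Configurations are then the $\Lambda$-points of an open subscheme of $\overline M_{0,J\cup*}$, on which $x_i-x_j$ is a local equation of $D_{ij}$.

Over a field, the *shape* of a three-point configuration is the unlabelled triple up to affine transformations. Equivalently, it is the unlabelled cross-ratio of the triple together with $\infty$.

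A *state* $(A\,|\,v\,|\,B)$ is a partition of the labels into $A$, $\{v\}$ and $B$, with $|A|=4$ and $|B|=3$, together with configurations on $A$ and $B$. It is a point of
$$D_A\cap D_B=\overline M_{0,A\cup*}\times\overline M_{0,B\cup*}.$$
We call $v$ the *middle label*. We now define curves through a state over a field.

**Moves.** Let $J$ be $A$ or $B$. Choose $i,j,y\in J$ with $x_i,x_j,x_y$ distinct. In the coordinate $\zeta=(x-x_i)/(x-x_j)$, the points $i,j,*,y$ lie at $0,\infty,1,\rho$, where $\rho=\zeta(x_y)$. If $J=A$, the fourth label $z$ lies at $\sigma=\zeta(x_z)\ne1$.

Keep $i,j,z,*$ and the other side of the state fixed. Place
$$v\text{ at }\zeta=\tau,\qquad y\text{ at }\zeta=\rho\tau\qquad(\tau\in\mathbb P^1).$$
The resulting curve in $D_{J\cup v}$ is the *move* of $y$ with *axis* $\{i,j\}$. At $\tau=1$ it passes through the given state. At $\tau=1/\rho$ it passes through a new state, in which $y$ is the middle label and $v$ replaces $y$ in $J$, at the position
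$$x_v=x_i+x_j-x_y. \tag{1}$$
This follows from $\zeta(x_i+x_j-x)=1/\zeta(x)$.

The move is *big* if $J=A$ and *small* if $J=B$. A big move is *pinned* if $z$ coincides with an axis point, say $x_z=x_i$. Otherwise it is *ordinary*.

Rescaling by $1/\tau$ shows that on a small move the node simply travels along a line on which the four labels of $A^c$ are fixed. So a small move contains four states, one for each possible middle label in $A^c$. The axis only specifies the state at which we leave it.

**Tails.** Suppose the configuration on $A$ has a coincident pair $P$. Letting $v$ travel along the line that carries this configuration gives a curve in $D_B\cap D_P$ through the state. We call it the *tail* of the state.

Along a big move or a tail, the set $B$ and its configuration are constant. We call them the *cargo*.

**Lemma 2.1.** *Each of these curves $R$ is smooth and rational, and meets the boundary as follows. Each divisor in the last column is met once, transversally.*

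| $R$ | divisors $D\supset R$, with $D\cdot R$ | other divisors meeting $R$ |
|---|---|---|
| ordinary big move | $D_B\ (-2)$ | $D_A,\ D_{ijzv},\ D_{ivy},\ D_{jvy},\ D_{zv},\ D_{zy}$ |
| pinned move | $D_B\ (-2),\ D_{iz}\ (-1)$ | $D_A,\ D_{ijzv},\ D_{izvy},\ D_{jvy}$ |
| small move | $D_A\ (-2)$; also $D_P\ (0)$ if $A$ has a coincident pair $P$ | $D_I$ for the four triples $I\subset A^c$ |
| tail | $D_B\ (-1),\ D_P\ (-1)$ | $D_A,\ D_{P\cup v}$, and $D_{kv}$ for $k\in A\setminus P$ |

*Let $\Sigma_R$ be the intersection of the boundary divisors of negative degree on $R$. Then $R$ is a fibre of a product $\phi_R$ of forgetful maps on $\Sigma_R$, and $\phi_R$ is smooth along $R$. Consequently $K_X\cdot R=1$ for a pinned move, and $K_X\cdot R=0$ in the other cases.*

*Proof.* Consider first an ordinary big move. The cross-ratios $(\rho,\sigma,\tau)$ define a birational morphism $\overline M_{0,6}\to(\mathbb P^1)^3$.

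Over the open set $\rho,\sigma\notin\{0,1,\infty\}$, consider the six sections $0,\infty,1,\sigma,\tau,\rho\tau$. They have transversal double collisions at $\tau=1,\ 1/\rho,\ \sigma,\ \sigma/\rho$, and ordinary triple collisions at $\tau=0,\infty$. Blowing up the collision loci gives a stable family. So the morphism is an isomorphism over this open set. This gives the last column, and $\phi_R$ records $\rho$, $\sigma$ and the cargo. The constant section $*$ is blown up twice, so $D_B\cdot R=-2$.

In the other three cases $R$ is a smooth fibre of a forgetful map $\overline M_{0,5}\to\overline M_{0,4}$, times a point. The forgotten point is $*$ for a pinned or small move, and $v$ for a tail. On such a fibre the $\psi$-class of the forgotten point has degree $2$, and the other four have degree $1$. This gives the remaining rows.

Finally, $K_X\cdot R=-2-\deg N_R$ and $N_{R/\Sigma_R}$ is trivial. ∎

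We also record the following. Where an ordinary big move meets $D_{ivy}$, the stable curve has three components, carrying $\{i,v,y\}$, $\{j,z\}$ and $B$. The configuration on $\{i,v,y\}$ is $(0,1,\rho)$, which has the shape of $\{x_i,x_j,x_y\}$. On the middle component, $j$ and $z$ lie at $x_j$ and $x_z$, and the two nodes lie at $x_i$ and $\infty$. The same holds with $i$ and $j$ exchanged.

## 3. The chain

### Half-chains

Work over $\mathbb F_p$, with labels $a,b,c,e,f,w_1,w_2,w_3$. Let $m\ge3$ and $\ell\ge1$ be integers with $m+2\ell\le p$. The integers in $[1-\ell,m+\ell]$ are then distinct modulo $p$.

Start from a state
$$(\{a,b,c,w\}\mid w'\mid\{e,f,w''\}),\qquad (x_a,x_b,x_c,x_w)=(0,1,m,1).$$
Here $w,w',w''$ are $w_1,w_2,w_3$ in an order fixed below, and the cargo is arbitrary for now. We perform big moves numbered $1,\dots,2m+2\ell-3$, with one small move between consecutive big moves.

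**Stage I** (big moves $1,\dots,2m-3$). The labels $a,b,c$ stay at $0,1,m$, and we always move the fourth label of $A$. The axis is $\{a,c\}$ for odd moves and $\{b,c\}$ for even moves. Each big move is followed by a small move with axis $\{e,f\}$. By (1), the fourth point of $A$ takes the positions
$$1,\ m-1,\ 2,\ m-2,\ \dots,\ m-1,\ 1. \tag{2}$$
Order the $w_k$ so that the state now reached is $(\{a,b,c,w_1\}\mid w_2\mid\{e,f,w_3\})$. In it, $x_{w_1}=x_b=1$.

**The pinned move** (big move $2m-2$). Move $c$ with axis $\{a,b\}$. This puts $w_2$ at $1-m$. After the coordinate change $x\mapsto1-x$ we have
$$(x_{w_1},x_a,x_{w_2},x_b)=(0,1,m,0).$$

**Stage II** (big moves $2m-1,\dots,2m+2\ell-3$). The labels $w_1,a,w_2$ stay at $0,1,m$, and we always move the fourth label of $A$. The axis is $\{a,w_2\}$ for odd moves and $\{w_1,w_2\}$ for even moves. Each big move is preceded by a small move with axis $\{e,w_3\}$. The fourth point takes the positions
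$$0,\ m+1,\ -1,\ m+2,\ \dots,\ 1-\ell,\ m+\ell. \tag{3}$$

All big moves in the two stages are ordinary. The last one has axis $\{a,w_2\}$. Its point on $D_{w_2vy}$ is the *exit point*. There, the triple $\{w_2,v,y\}$ has shape $\{1-\ell,1,m\}$; we call it the *exit triple*. The middle component carries $w_1$ and $a$ at $0$ and $1$. The exit triple is attached to it at $m$, and the cargo at $\infty$.

**The beginning.** Add the small move through the initial state, and count it as part of Stage I. On this small move, choose either the state with middle label $e$ or the state with middle label $f$. Attach the tail of that state; its coincident pair is $\{b,w\}$.

The result is a *half-chain* with parameters $(m,\ell)$. Its components are, in order: tail, small, big, small, big, …, small, big. The label $a$ always belongs to $A$. By (1), all cargos in a half-chain have the same shape. This shape is also the unlabelled cross-ratio of $A^c$ on each small move.

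### Joining two half-chains

Fix integers $m\ge3$ and $\ell>m^2$. Let $p$ be a prime that is sufficiently large in terms of $m$ and $\ell$. Take a first half-chain with parameters $(m,\ell)$, and a second with parameters
$$(m',\ell')=(p+1-m,\ 1).$$

Identify their label sets as follows. Match $a$ with $a$ and $w_1$ with $w_1$. Match the exit triple of each half with the final cargo set of the other, by any bijections. Choose the initial cargos so that the configurations on the matched triples agree. This is possible because (1) is invertible, and the exit triple does not depend on the cargo.

The two exit points then coincide exactly when
$$(0,1,m,\infty)\ \text{ is projectively equivalent to }\ (0,1,\infty,m').$$
The map $x\mapsto m'x/(x-m)$ shows that this condition is
$$m+m'=1, \tag{4}$$
which holds in $\mathbb F_p$. Call the common exit point the *junction*.

Let $Z\subset X_{\mathbb F_p}$ be the reduced union of the two halves. Fix either tail for the second half. Write $Z^e$ and $Z^f$ for the two versions of $Z$ given by the two tails of the first half.

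The *gap ratio* of a triple of distinct rational numbers is its larger gap divided by its smaller gap. It determines the shape over $\mathbb Q$. The cargo shapes in our two halves are the reductions of
$$\{1-m,0,1\}\quad\text{and}\quad\{1-\ell,1,m\},$$
with gap ratios $m-1\ge2$ and $\ell/(m-1)>m$. So, for large $p$, these shapes are different and neither has a nontrivial symmetry.

Here and below, "large $p$" means that $p\ge m+2\ell$ and that finitely many nonzero rational numbers, depending only on $m$ and $\ell$, are units at $p$.

## 4. The chain is embedded

**Proposition 4.1.** *Consecutive components of $Z$ meet at one point, with distinct tangent lines, and there are no other intersections. Thus $Z$ is a nodal curve of arithmetic genus $0$.*

*Proof.* At each prescribed intersection, one branch lies in a boundary divisor to which the other is transversal. So the tangent lines are distinct. We must exclude other intersections.

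Within a stage, five labels stay in place. The other three are $w_1,w_2,w_3$ in Stage I and $b,c,f$ in Stage II. From one big move to the next, these three are permuted cyclically among their roles: in $A$, in the middle, and in $B$.

Put the axis of the small moves at $0,1$. The third point of $B$ then alternates between two positions $\mu$ and $1-\mu$. These are different, because the shape has no symmetry. So the roles and this position recur together only after a multiple of six big moves. Moreover, in each of (2) and (3), the terms whose indices have the same parity are distinct.

*Step 1: the big moves and the tail of one half are pairwise disjoint.*

The cargo set of the tail contains two of the $w_k$, so it is not the cargo set of a big move. The only other triple whose divisor meets the tail is $P\cup v$. At that point two labels of the triple coincide, so it cannot be a cargo. Thus the tail meets no big move.

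The cargo sets of all big moves contain $e$. Hence two big moves that meet have the same cargo set, and so the same cargo.

Suppose they belong to the same stage. Their numbers then differ by a multiple of six, so they have the same $i,j,v,y$. They have different $x_y$, hence different constant cross-ratios $\rho$. They are therefore disjoint.

Otherwise their common cargo set is $\{e,f,w_3\}$. Let $\beta$ be the cargo of the pinned move. An even move with this cargo set has cargo $\beta$. An odd one has cargo $(e\,f)\beta$ in Stage I and $(e\,w_3)\beta$ in Stage II. These three configurations are distinct, so both moves are even.

On each even move with this cargo set, the cross-ratio
$$\frac{(x_b-x_{w_1})(x_c-x_{w_2})}{(x_b-x_{w_2})(x_c-x_{w_1})}$$
is constant. Its value is:

- $\big(\frac{x-1}{x-m}\big)^{\pm1}$ in Stage I, for an integer $1<x<m$;
- $0$ on the pinned move;
- $\big(\frac{x}{x-m}\big)^{\pm1}$ in Stage II, for an integer $m<x<m+\ell$.

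In the first half, these are a negative rational number, zero, and a positive rational number, taken from finite lists independent of $p$. They remain distinct for large $p$. In the second half, with $m'$ in place of $m$, Stage II has no even move, and the Stage I values are nonzero modulo $p$. This proves Step 1.

*Step 2: the small moves of $Z$ are pairwise disjoint.*

For use in Step 4, temporarily extend Stage II of each half by the small move through the final state of its last big move.

Two small moves that meet lie in the same divisor of type $(4,4)$. They have the same set $A$, since $a\in A$. They also have the same configuration on $A$ and the same cross-ratio on $A^c$.

The cross-ratio forces them into the same half, because the two cargo shapes differ. They are in the same stage, because $A\supset\{b,c\}$ in Stage I and not in Stage II. Equality of $A$ and of the labelled cross-ratio on $A^c$ now shows that they are separated by a multiple of six big moves. But then their configurations on $A$ differ.

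*Step 3: big moves or tails from different halves meet only at the junction.*

Let $R$ and $R'$ be such curves in the first and second half, with cargo sets $B$ and $B'$, and let $q\in R\cap R'$. Since the shapes differ, $B\ne B'$. Also $a\notin B'$, and the three points of $B'$ are distinct at $q$.

By Lemma 2.1, $R$ is an ordinary big move and $B'=\{i,v,y\}$ for an axis label $i\neq a$. (For the pinned move, the only available triple contains $a$.) Hence $\{x_i,x_j,x_y\}$ has the cargo shape of the second half. For large $p$, its gap ratio must then be $\ell/(m-1)$.

In Stage I the gap ratios are less than $m$. In Stage II the gaps are $(m-1,k)$ with $1\le k\le\ell$ for odd moves, and $(m,k)$ with $1\le k<\ell$ for even moves. Since $\ell>m^2$, only the last move has the required ratio. Its axis is $\{a,w_2\}$, so $q$ is the junction. By Step 1, $R'$ is the last move of the second half.

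*Step 4: a small move meets a big move or tail only as prescribed.*

A point of a small move lies on a divisor $D_A$ with $a\in A$ and $|A|=4$, and on no $D_I$ with $I\subset A$ and $|I|=3$.

By Lemma 2.1, a big move or tail meets divisors of type $(4,4)$ only at its initial and final states (one state, for a tail), with one exception. The exception is the point of the pinned move on $D_{bcw_1w_2}=D_{aefw_3}$. This point lies on $D_{efw_3}$, so it lies on no small move.

Each of the states just listed lies on its adjacent small move, possibly a temporary one. By Step 2 it lies on no other. ∎

The curve $Z$ is a local complete intersection in a smooth fivefold, and it contains two pinned moves. Lemma 2.1 and Riemann–Roch give
$$K_X\cdot Z=2,\qquad \chi(N_Z)=-K_X\cdot Z+2=0. \tag{5}$$

## 5. Deformations of the chain

Let $\Lambda$ be $\mathbb F_p[\epsilon]/(\epsilon^2)$ or $\mathbb Z/p^2$. In the second case put $\epsilon=p$. A *deformation* of a subscheme of $X_{\mathbb F_p}$ is a flat lifting to a subscheme of $X_\Lambda$.

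At a node, a deformation has completed local ring
$$\Lambda[[u,u']]/(uu'-s\epsilon),\qquad s\in\mathbb F_p.$$
The node *persists* if $s=0$. In that case each branch deforms, and the two deformed branches share the $\Lambda$-point $u=u'=0$.

Let $R$ be a component contained in a boundary divisor $D$. Let $g$ be the canonical section of $\mathcal O(D)$, restricted to the deformation. Along $R$ and away from the nodes, $g=\epsilon h$ for a unique section $h$ of $\mathcal O(D)|_R$.

Consider a node where $R$ has coordinate $u$ and the other branch is transversal to $D$. In a local frame, $g=\gamma u'+\epsilon\theta$ with $\gamma$ a unit. Hence on $R$ we have
$$h=\frac{\gamma s}{u}+\theta. \tag{6}$$
So $h$ has at most a simple pole there, and it is regular exactly when the node persists.

**Lemma 5.1.** *Let $R$ be a move in $Z$. In a deformation of an open subset of $Z$ containing $R$, one of the two nodes on $R$ persists if and only if the other does.*

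*Proof.* Take the divisor $D\supset R$ with $D\cdot R=-2$. Both neighbours of $R$ are transversal to $D$. If $q,q'$ are the two nodes, then $h$ is a global section of the trivial bundle $\mathcal O(D)|_R(q+q')$. So either $h=0$, or $h$ has poles at both nodes. ∎

Number the components $R_0,R_1,R_2,\dots$, starting from the tail of the first half. Thus $R_1$ is a small move and $R_2$ is big move $1$. Let $Z'=R_2\cup R_3\cup\cdots$. This curve is the same for $Z^e$ and $Z^f$.

**Lemma 5.2.**

(a) *A deformation of $Z'$ over $\mathbb F_p[\epsilon]/(\epsilon^2)$ in which all nodes persist is trivial. The same holds for $Z$.*

(b) *In a deformation of $Z$ over $\mathbb Z/p^2$, no node persists.*

*Proof.* Consider a deformation of $Z'$, over either ring, in which all nodes persist. Each component $R$ deforms to a smooth proper curve $\mathcal R$ over $\Lambda$.

If $D\cdot R<0$, then $H^0(\mathcal R,\mathcal O(D))=0$. Hence $\mathcal R\subset\Sigma_R$. Since $H^0(\mathcal R,\mathcal O)=\Lambda$, the map $\phi_R$ is constant on $\mathcal R$.

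It follows that each node other than the junction deforms to a state over $\Lambda$. The transversal intersection $\mathcal R_2\cap D_{abcw}$ supplies a deformed initial state. Consecutive states are still related by (1), since that relation only expresses the constancy of $\rho$, $\sigma$ and the other side. The junction deforms inside the intersection of the two cargo divisors. It is still described by the last paragraph of Section 2, since its three moduli are $\rho$, $\sigma$ and the cargo.

Write the initial configuration of the first half as $(0,1,M,1+\delta)$. An odd move followed by an even move in Stage I sends the fourth point from $x$ to $M-x$, and then to $x+1$. At the end of Stage I it is therefore at $M-(m-1+\delta)$. The deformed pinned move lies in $D_{bw_1}$, so this position equals $1$. Thus
$$M=m+\delta .$$
After the pinned move and the change $x\mapsto 1-x$, the configuration is $(0,1,M,0)$.

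In the second half we get $M'=m'+\delta'$ in the same way. Its tail has negative degree on the divisor of its coincident pair, which forces $\delta'=0$. The junction requires $M+M'=1$, as in (4). Since $m+m'=p+1$ as integers, we conclude that
$$\delta=-p\quad\text{in }\Lambda. \tag{7}$$

For (a), equation (7) gives $\delta=0$, $M=m$ and $M'=m'$. So all configurations on the sets $A$ are undeformed. Hence the two exit triples are undeformed. They are the final cargos, so by (1) all cargos are undeformed. Each $\mathcal R$ therefore lies in the original fibre of $\phi_R$, and is the trivial deformation.

For $Z$ itself, the node $\mathcal R_1\cap\mathcal R_2$ equals $\mathcal R_2\cap D_{abcw}$, so it is undeformed. Since $\phi_{R_1}$ is constant on $\mathcal R_1$, the curve $\mathcal R_1$ is trivial. The same argument then applies to $\mathcal R_0$.

For (b), if one node of $Z$ persists then all do, by Lemma 5.1. The tail $R_0$ then forces $\delta=0$. This contradicts (7), because $p\neq0$ in $\mathbb Z/p^2$. ∎

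**Proposition 5.3.** *For at least one $Z\in\{Z^e,Z^f\}$ we have $H^0(N_Z)=H^1(N_Z)=0$.*

*Proof.* By (5) it suffices to treat $H^0$. Suppose there are nonzero sections $\xi^e$ of $N_{Z^e}$ and $\xi^f$ of $N_{Z^f}$. By Lemmas 5.1 and 5.2(a), the node $q=R_1\cap R_2$ persists in neither of the corresponding first-order deformations.

The curve $R_1$ lies in $D=D_{abcw}$ and in $D'=D_{bw}$, with degrees $-2$ and $0$. The curve $R_2$ is transversal to both divisors at $q$.

Choose a global coordinate $u$ on $R_1$ with $u(q)=0$, such that the two possible tails are attached at finite points $u_e\ne u_f$. Choose isomorphisms
$$\mathcal O(D)|_{R_1}\cong\Omega^1_{R_1},\qquad \mathcal O(D')|_{R_1}\cong\mathcal O_{R_1}.$$
Scale them so that a fixed nonzero tangent vector of $R_2$ at $q$ has normal components $(du,1)$ with respect to $(D,D')$.

Apply the construction of $h$ to $D$ and to $D'$. A first-order deformation $\xi$ then gives a rational form $\omega_\xi$ and a rational function $h_\xi$ on $R_1$, both linear in $\xi$. By (6) and our scaling, their polar parts at $q$ are $s\,du/u$ and $s/u$, with the same $s$. Scale $\xi^e$ and $\xi^f$ so that $s=1$.

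The form $\omega_{\xi^e}$ has at most one other pole, a simple one at $u_e$. The function $h_{\xi^e}$ is regular at $u_e$ and extends over the tail, because both branches lie in $D'$. On the tail it is a section of $\mathcal O(-1)$, so it vanishes at $u_e$. Therefore
$$\omega_{\xi^e}=\frac{du}{u}-\frac{du}{u-u_e},\qquad h_{\xi^e}=\frac1u-\frac1{u_e}.$$
The same formulas hold with $f$ in place of $e$.

Remove both tails, including both attaching points. What remains is a common open subset of $Z^e$ and $Z^f$ that contains $Z'$. On it, $\eta=\xi^e-\xi^f$ is a first-order deformation in which $q$ persists. Its normal components at $q$ are
$$(\omega_\eta,h_\eta)(q)=\Big(\frac1{u_e}-\frac1{u_f}\Big)\,(du,-1). \tag{8}$$

By Lemma 5.1, all nodes of $Z'$ persist under $\eta$. By Lemma 5.2(a), the induced deformation of $Z'$ is trivial. So the displacement of the node $q$ is tangent to $R_2$, and its normal components are a multiple of $(du,1)$. By (6) with $s=0$, these components are the left side of (8). This is a contradiction, since $p\ne2$ and $u_e\ne u_f$. ∎

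## 6. Proof of Theorem A for $n=8$

Let $\mathcal S$ be the set of smooth rational curves in $X_{\mathbb C}$ that meet $M_{0,8}$, have normal bundle $\mathcal O(-1)^{\oplus4}$, and are transversal to every boundary divisor.

Choose $Z$ as in Proposition 5.3. Since $Z$ is a local complete intersection with $H^0(N_Z)=H^1(N_Z)=0$, the Hilbert scheme of $X_{\mathbb Z_p}$ is étale over $\mathbb Z_p$ at $[Z]$ (see [Ko, §I.2]). So $Z$ lifts to a flat closed subscheme $\mathcal Z\subset X_{\mathbb Z_p}$. Let $C$ be its generic fibre, viewed over $\mathbb C$ through an embedding $\mathbb Q_p\hookrightarrow\mathbb C$.

**Proposition 6.1.** *The curve $C$ belongs to $\mathcal S$.*

*Proof.* At a node of $Z$, the completed local ring of $\mathcal Z$ is $\mathbb Z_p[[u,u']]/(uu'-t)$ for some $t\in p\mathbb Z_p$. Lemma 5.2(b) gives $t\ne0$. Hence $C$ is smooth. It is connected of genus $0$, because $Z$ is reduced and geometrically connected of arithmetic genus $0$.

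By semicontinuity $H^0(N_C)=H^1(N_C)=0$, so $N_C\cong\mathcal O(-1)^{\oplus4}$. No boundary divisor contains $Z$, so none contains $C$.

Let $D$ be a boundary divisor. Since $\mathcal Z$ is proper over a henselian ring, the connected components of the Cartier divisor $D|_{\mathcal Z}$ correspond to those of $D\cap Z$. Each has the same degree on $C$ as on $Z$.

Every boundary divisor through a node of $Z$ contains one of the two branches. So by Lemma 2.1, a connected component of $D\cap Z$ is one of the following. In computing its degree, each neighbouring branch contributes $+1$.

- A smooth point of $Z$, with transversal intersection: degree $1$.
- A single move: degree $-2+2=0$.
- A single tail: degree $-1+1=0$.
- A tail with its adjacent small move: degree $-1+0+1=0$.
- A pinned move with its two adjacent small moves: degree $-1+0+0+2=1$.

All these degrees are at most $1$. Hence $D\cap C$ is reduced. ∎

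**Proposition 6.2.** *The union of the curves in $\mathcal S$ is Zariski dense in $X_{\mathbb C}$.*

*Proof.* Let $Y$ be the closure of the union. It is invariant under $S_8$. It is also invariant under $\mathrm{Aut}(\mathbb C)$, so it is defined over $\mathbb Q$. By Proposition 6.1, its closure $\mathcal Y$ in $X$ over $\mathbb Z$ contains every chain $Z$ chosen above.

Suppose $Y\ne X_{\mathbb C}$. Every component of $Y$ meets the interior, so $Y$ contains no boundary divisor.

Fix $A$ with $|A|=4$. The open stratum of $D_A$ is an open subscheme of $\mathbb A^4_{\mathbb Z}$ with coordinates $(M,x,\mu,t)$. Here $A$ has configuration $(0,1,M,x)$, the labels of $A^c$ lie at $0,1,\mu,\infty$, and the node on their component lies at $t$. Some nonzero polynomial $F\in\mathbb Z[M,x,\mu,t]$ vanishes on the intersection of $\mathcal Y$ with this stratum.

Fix integers $m\ge3$, $\ell>m^2$ and $x\ge2$. For every large prime $p$, the integer $x$ occurs in the list (2) for the second half-chain, whose parameter is $m'=p+1-m$. After relabelling, the corresponding small move is the curve
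$$\Big(1-m,\ x,\ \frac{\ell+m-1}{\ell},\ t\Big),\qquad t\text{ arbitrary}.$$
So the polynomial $F\big(1-m,x,\frac{\ell+m-1}{\ell},t\big)\in\mathbb Q[t]$ vanishes modulo all large primes. It is therefore zero.

The triples $\big(1-m,x,\frac{\ell+m-1}{\ell}\big)$ are Zariski dense in $\mathbb A^3$. Hence $F=0$, a contradiction. ∎

## 7. Proof of Theorem A for $n>8$

For $C\in\mathcal S$, let $S_C\subset\overline M_{0,9}$ be the universal curve over $C$. It is a smooth surface, because $C$ is transversal to every boundary divisor. Let $\sigma_1,\dots,\sigma_8$ be its marked sections.

**Lemma 7.1.** *For every $k$, all but finitely many $C\in\mathcal S$ have the property that $S_C\to C$ has at least $k$ unmarked sections of negative self-intersection.*

*Proof.* Put $r_i=-\sigma_i^2=\psi_i\cdot C$. This is the degree of the image of $C$ under Kapranov's morphism to $\mathbb P^5$ associated with the $i$-th marking [Ka]. That morphism embeds $M_{0,8}$, so $r_i>0$.

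On this $\mathbb P^5$, every cross-ratio is a quotient of forms of degree at most two. The cross-ratios embed $\overline M_{0,8}$ in a product of lines. So a bound on any one $r_i$ bounds the degree of $C$. The curves in $\mathcal S$ are isolated points of the Hilbert scheme, so only finitely many satisfy such a bound. It therefore suffices to find at least $r_i/5$ negative sections, for some $i$.

Since $M_{0,8}$ is affine, $S_C$ has a singular fibre. An end component of this fibre carries at least two marked points. Call two of them $1$ and $2$.

In every fibre, contract all components outside the chain joining $\sigma_1$ to $\sigma_2$. This can be done by successively contracting end components, which are $(-1)$-curves. We obtain a smooth surface $S'$, and $S_C\to S'$ is an isomorphism near $\sigma_1\cup\sigma_2$. The chosen fibre becomes smooth. It contains a point $q\notin\sigma_1\cup\sigma_2$ that is blown up in $S_C$.

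Number the components of the singular fibre of $S'$ over $t$ by $0,\dots,k_t$, starting from $\sigma_1$. We have $k_t\le5$. Choose integers $0\le\lambda_t\le k_t$, and contract all components except the $\lambda_t$-th. This gives a ruled surface on which $\sigma_1$ and $\sigma_2$ are disjoint, with self-intersections
$$-r_1+\sum\lambda_t\qquad\text{and}\qquad -r_2+\sum(k_t-\lambda_t).$$
These add up to zero, so $\sum k_t=r_1+r_2$.

If $\sum\lambda_t=r_1$, the ruled surface is $\mathbb P^1\times\mathbb P^1$, with $\sigma_1$ and $\sigma_2$ horizontal. The horizontal section through $q$ has negative strict transform in $S_C$. In $S'$ it meets the $\lambda_t$-th component of each singular fibre. So different solutions $(\lambda_t)$ give different sections.

A solution exists, since $0<r_1<\sum k_t$. It has at least $r_1/5$ positive entries, and at least one entry with $\lambda_{t'}<k_{t'}$. Moving one unit to $t'$ from any other positive entry gives another solution. So there are at least $r_1/5$ solutions. ∎

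Choose distinct unmarked negative sections $\Gamma_9,\dots,\Gamma_n$ of $S_C$. They define a rational map $C\dashrightarrow M_{0,n}$, which extends to a morphism $C\to\overline M_{0,n}$. Its composition with the forgetful map to $\overline M_{0,8}$ is the inclusion of $C$. So it is an embedding, and its image $\widetilde C$ is a smooth rational curve meeting $M_{0,n}$.

**The curve $\widetilde C$ is negative.** Let $W$ be the $(n-8)$-fold fibre product of $\overline M_{0,9}$ over $\overline M_{0,8}$. The natural morphism $\overline M_{0,n}\to W$ is an open immersion on $M_{0,n}$. It maps $\widetilde C$ isomorphically onto the curve $\overline C=(\Gamma_9,\dots,\Gamma_n)$.

Sections of the smooth surface $S_C$ avoid the nodes of the fibres. So $W\to\overline M_{0,8}$ is smooth along $\overline C$, and there is an exact sequence
$$0\to\bigoplus_{i=9}^n\mathcal O(\Gamma_i^2)\to N_{\overline C/W}\to\mathcal O(-1)^{\oplus4}\to0 .$$
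Thus $H^0(N_{\overline C/W})=0$. The differential $N_{\widetilde C}\to N_{\overline C/W}$ is generically an isomorphism, so it is injective as a map of sheaves. Hence $H^0(N_{\widetilde C})=0$.

**The curves $\widetilde C$ are dense.** Put the first three markings at $0,1,\infty$. Let $F(x_4,\dots,x_n)$ be a nonzero polynomial, of degree $d$. By Proposition 6.2 and Lemma 7.1, there is $C\in\mathcal S$ such that:

- $F$ restricts to a nonzero polynomial in $\mathbb C(C)[x_9,\dots,x_n]$;
- $S_C$ has at least $(d+1)(n-8)$ unmarked negative sections.

Regard these sections as elements of $\mathbb C(C)$, and choose $n-8$ disjoint sets of $d+1$ of them. A nonzero polynomial of degree at most $d$ cannot vanish on the product of these sets. So $F$ does not vanish on some $\widetilde C$.

Together with Lemma 1.1, this proves Theorem A. ∎

## 8. Proof of Proposition B

For $k\ge6$, let $V_k\subset\overline M_{0,k}$ be the complement of all boundary divisors other than the $D_{ij}$ with $i,j<k$. Kapranov's morphism for the $k$-th marking identifies $V_k$ with an open subset of $\mathbb P^{k-3}$ [Ka]. This subset consists of the tuples $(x_1,\dots,x_{k-1})$ with no three entries equal, up to affine transformations.

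Let $T\subset\overline M_{0,2g+2}$ be one of Chen's curves. It parametrizes the branch points of hyperelliptic curves carrying a differential with zeros of type $(2g-2)$ or $(g-1,g-1)$.

In the first case the zero is a Weierstrass point. Take it as the last marking, and put $k=2g+2$. In the second case the two zeros are exchanged by the hyperelliptic involution. Add their common image as a last marking, and put $k=2g+3$. In both cases we obtain a complete curve $T'\subset\overline M_{0,k}$ mapping onto $T$.

We use the description of the cusps in [Ch, proofs of Prop. 2.2 and Thm. 1.5]. At a cusp the stable hyperelliptic curve is irreducible, and the zeros remain distinct smooth points of it. The associated pointed rational curve consists of a main component with one two-pointed tail for each node. So the last marking lies on the main component, away from the nodes and the other markings. Hence $T'\subset V_k$.

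Since $T'$ is complete, its translates by the elements of $\mathrm{PGL}_{k-2}$ near the identity remain in $V_k$. They sweep out an open subset of $\overline M_{0,k}$, and their images sweep out an open subset of $\overline M_{0,2g+2}$. This gives a nontrivial deformation of the map from the complete Teichmüller curve. In particular, $T$ moves. ∎
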